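# ON THE POLES OF THE ZETA FUNCTION FOR THE QUINTIC PREHOMOGENEOUS VECTOR SPACE

Claude

*Autonomous unpublished manuscript*

**Introduction**

Let $W=\mathbb Q^4$ and $U=\mathbb Q^5$, with bases $e_k$ and $f_j$, and let
$$G=\mathrm{GL}(W)\times \mathrm{GL}(U),\qquad V=\mathrm{Hom}(W,\wedge^2U^*).$$
We use the coordinates $x_{kij}=x(e_k)(f_i,f_j)$, $i<j$. The space $(G,V)$ is prehomogeneous. Its relative invariant $P$ has degree 40 and character $\chi(g)=(\det g_1)^{-10}(\det g_2)^{-16}$. Put $V^{\rm ss}=\{P\ne0\}$.

By Wright and Yukie [19], the orbits in $V^{\rm ss}_{\mathbb Q}$ correspond to étale quintic algebras $A_x$. By Bhargava [3], the orbits of $\Gamma=\mathrm{GL}_4(\mathbb Z)\times\mathrm{SL}_5(\mathbb Z)$ in $V_{\mathbb Z}$ correspond to quintic rings with a sextic resolvent, and $P$ is the discriminant. Let $L$ be the set of $x\in V^{\rm ss}_{\mathbb Q}$ for which $A_x$ is a field. The other points of $V^{\rm ss}_{\mathbb Q}$ are called reducible. For $l=0,1,2$, let $V_l\subset V^{\rm ss}_{\mathbb R}$ be the orbit with algebra $\mathbb R^{5-2l}\times\mathbb C^l$, and put $n_l=120,12,8$ respectively.

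Let $\varphi$ be a $G_{\mathbb Z/n\mathbb Z}$-invariant function on $V_{\mathbb Z/n\mathbb Z}$ for some $n$. We study the zeta function
$$\xi_l(\varphi,s)=\sum_{x\in\Gamma\backslash(L\cap V_{\mathbb Z}\cap V_l)}\frac{\varphi(x)}{\#\Gamma_x\,|P(x)|^s}.$$

The convergence of zeta functions of prehomogeneous vector spaces was studied by Yukie [20], [21], and settled in great generality by Saito [11] and Finis–Lapid [6]. The purpose of the program of [19] was to go on to find the poles and to isolate the contribution of fields. For cubic rings, Shintani [15] found poles at $1$ and $5/6$, which led to the secondary term for cubic fields [5], [17]. For quartic rings, Yukie [20] obtained a principal part formula, and Shankar–Tsimerman [14] recently obtained secondary terms for smoothed counts of rings and fields.

In the quintic case, Kable–Yukie [8] proved upper bounds, Bhargava [4] found the main term, and Shankar–Tsimerman [13] obtained a power saving. Tajima–Yukie [16] showed that the singular set has 61 strata. The $b$-function allows poles at $1,\frac9{10},\frac56,\frac34,\frac7{10},\frac23$. To our knowledge, no error exponent below $39/40$ was available, and it was not known which pole follows $s=1$. In this paper we determine that pole and its residue.

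Let $m(x)$ be the $4\times4$ matrix $(x_{k1j})$, and let $\varphi^\flat(m)$ be the average of $\varphi$ over the other 24 coordinates. Put
$$\zeta(\varphi^\flat,z)=\sum_{m\in \mathrm{GL}_4(\mathbb Z)\backslash \mathrm M_4(\mathbb Z),\ \det m\ne0}\varphi^\flat(m)|\det m|^{-z}.$$
By [7], this is $\zeta(z)\zeta(z-1)\zeta(z-2)\zeta(z-3)$ times a Dirichlet polynomial, which is $1$ if $\varphi=1$. Let $B=\Gamma(\frac13)^2/\Gamma(\frac23)$ and
$$c_l=\frac{\zeta(2)^2\zeta(3)^2\zeta(4)^2\zeta(5)}{2n_l},\qquad
R_l(\varphi)=-\,3^{(3-l)/2}\,\pi B^2\,\frac{\zeta(2)\zeta(3)\zeta(4)}{2n_l}\,\zeta(\varphi^\flat,\tfrac73).$$
We write $\overline\varphi$ for the mean of $\varphi$, and $\widetilde\psi(s)=\int_0^\infty\psi(t)t^{s-1}dt$.

**Theorem (0.1)** *There is an absolute constant $\delta>0$ such that $\xi_l(\varphi,s)$ continues meromorphically to $\mathrm{Re}(s)>\frac56-\delta$. It is holomorphic there except for at most simple poles at $s=1$ and $s=\frac56$, with residues $c_l\overline\varphi$ and $R_l(\varphi)$. For every $\psi\in C_c^\infty(\mathbb R_+)$,*
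$$\sum_{x\in\Gamma\backslash(L\cap V_{\mathbb Z}\cap V_l)}\frac{\varphi(x)}{\#\Gamma_x}\,\psi\Big(\frac{|P(x)|}X\Big)=c_l\overline\varphi\,\widetilde\psi(1)X+R_l(\varphi)\widetilde\psi(\tfrac56)X^{5/6}+O_{\varphi,\psi}(X^{5/6-\delta}).$$

In particular there is no pole at $9/10$. Since $\zeta(\frac73)\zeta(\frac43)\zeta(\frac13)\zeta(-\frac23)>0$, the smoothed count of orders in quintic fields, taken with their resolvents, has a negative secondary term of order $X^{5/6}$ in each signature.

**Corollary (0.2)** *Suppose that $\varphi$ vanishes at all reducible points, as happens if it requires some prime to be inert. Then the error term in Theorem (0.1) is $O(X^{3/4+\epsilon})$.*

One may impose maximality and splitting conditions at finitely many primes. We do not obtain the uniformity in $\varphi$ needed to sieve to maximal orders, so we make no claim about a secondary term for fields.

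As in [20], [21], [4], we estimate an incomplete theta series on a Siegel set. Before doing so, we change the test function at one prime. This multiplies $\xi_l$ by a harmless factor and makes the terms of size $X$, $X^{9/10}$ and $X^{7/8}$ disappear before any integration. The step is in the spirit of the special test functions of Sato–Shintani [12] and the regularization of Kudla–Rallis [10]. A single singular orbit survives, and its contribution is a period of the Segre cubic.

We choose the test function in §2 and locate the relevant part of the Siegel set in §3. Reducible points are treated in §§4–5. We compute the period in §6 and finish the proof in §7.

## §1 Preliminaries

We put $a^+=\max(a,0)$, $a^-=\max(-a,0)$ and $\mathbf e(a)=e^{2\pi ia}$. The dual space of $V$ is $V^*=W\otimes\wedge^2U$, and $D_x$ is the discriminant of $A_x$.

We use the following facts from [19], [3]. The Pfaffian $\frac12x(v)\wedge x(v)$ is a quadratic map $W\to\wedge^4U^*\cong U$. Over any field, $P(x)\neq0$ exactly when its zero scheme consists of five distinct points of $\mathbb P(W)$ in general position. Over $\mathbb C$, the stabilizer of $x$ modulo the kernel of the action is the symmetric group of these points. If $x\in V^{\rm ss}_{\mathbb Q}\cap V_{\mathbb Z}$, its ring $R_x$ is an order of $A_x$, and $W_{\mathbb Z}=R_x/\mathbb Z$. Under this identification the five points are the images of the primitive idempotents of $A_x\otimes\mathbb C$. Every maximal order occurs as some $R_x$.

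We need one explicit point. Identify $U_{\mathbb Z}$ with $\{(u,u')\in\mathbb Z^3\times\mathbb Z^3\mid\sum u_j=\sum u_j'\}$, and put
$$\omega_j=u_j\wedge u_j'\ \ (j\le3),\quad \omega_4=-(u_1-u_2')\wedge(u_2-u_3'),\quad\omega_5=(u_1-u_3')\wedge(u_2-u_1').\tag{1.1}$$
Then $\sum\omega_j=0$. Let $x_0(e_k)=\omega_k$ for $k\le 4$. The six vectors $\omega_i\wedge\omega_j$ ($i<j\le4$) generate $U_{\mathbb Z}$ and have sum zero. So the zero scheme is defined by the equality of all products $v_iv_j$ ($i<j$), and it consists of five points in general position in every characteristic. Hence $|P(x_0)|=1$.

We regard $\varphi$ as a function on the finite adeles supported in $V_{\widehat{\mathbb Z}}$. Let $G^1=\{g\in G_{\mathbb R}\mid |\det g_1|=\det g_2=1\}$, and give $G^1/\Gamma$ measure 1. Let $\Phi\in C_c^\infty(V_l)$ be invariant under $\mathrm O(4)\times\mathrm{SO}(5)$. For $S\subset V_{\mathbb Q}$ and $X=\lambda^{40}$, define
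$$\Theta_S(g)=\sum_{x\in S}\varphi(x)\Phi(\lambda^{-1}gx).$$
Singular points never contribute to this sum. Define $\psi$ by $\psi(|P(x)|)=\int_{G^1}\Phi(gx)dg$ for $x\in V_l$. Every $\psi\in C_c^\infty(\mathbb R_+)$ arises in this way, and the sum in Theorem (0.1) equals $\int_{G^1/\Gamma}\Theta_L\,dg$. The volume of $\Gamma\backslash\{x\in V_l\mid|P(x)|\le1\}$ is $c_l$ ([4], §2.6), so
$$\int\Phi(x)|P(x)|^{s-1}dx=c_l\widetilde\psi(s).\tag{1.2}$$

An element $g\in G^1$ gives norms $|v|=\|g_1v\|$ and $|u|=\|g_2u\|$ on $W$ and $U$. Fix a fundamental domain $\mathcal D$ for $G^1/\Gamma$ in a Siegel set. Each $g\in\mathcal D$ is a bounded element times $(\mathrm{diag}(\lambda^{\alpha_k}),\mathrm{diag}(\lambda^{\beta_j}))$, where $t(g)=(\alpha,\beta)$ lies in the cone
$$\alpha_1\le\dots\le\alpha_4,\qquad\beta_1\le\dots\le\beta_5,\qquad\textstyle\sum\alpha_k=\sum\beta_j=0.$$
The successive minima of $W_{\mathbb Z}$ and $U_{\mathbb Z}$ are $\asymp\lambda^{\alpha_k}$ and $\asymp\lambda^{\beta_j}$. Put $q_k=\alpha_{k+1}-\alpha_k$ and $r_j=\beta_{j+1}-\beta_j$. We write a linear form in $(q_1,q_2,q_3;r_1,\dots,r_4)$ as its list of coefficients. For example, the sum of the positive roots is
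$$2\rho=[3,4,3;4,6,6,4].$$
The set of $g$ with $t(g)=t+O(1/\log\lambda)$ has measure $\ll\lambda^{-2\rho(t)}$. Thus, up to powers of $\log\lambda$, which we suppress, an integral over a bounded range of $t$ is estimated by maximizing an exponent.

We also use Siegel's formula. For a random lattice of rank $n$ and covolume 1, let $g'$ denote the quotient by a primitive vector $v$, rescaled to covolume 1. Then
$$\int\sum_{\pm v}F(|v|,g')\,dg=\frac{\mathrm{vol}(S^{n-1})}{2\zeta(n)}\int_0^\infty\!\!\int F(H,g')\,dg'\,H^n\,d^\times H,\tag{1.3}$$
where $dg$ and $dg'$ are probability measures.

## §2 The test function

Fix a prime $p$. In this section all groups and spaces are over $\mathbb Q_p$, $K=G_{\mathbb Z_p}$, and $(g\phi)(x)=\phi(g^{-1}x)$. For $\phi\in\mathscr S(V)$, let $\phi^\flat$ be its integral along the fibers of $m$. The Fourier transform of $\phi^\flat$ is the restriction of $\widehat\phi$ to $W\otimes(f_1\wedge U)$.

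The rank of $y\in V^*$ is its rank as a map $W^*\to\wedge^2U$. Let $Y_0$ be the set of $y$ of rank at most 3. Let $Y_1$ be the set of $y$ of rank 4 which lie in $W\otimes(u\wedge U)$ for some $u$. The line through $u$ is determined by $y$, the set $Y_1$ is a single orbit, and $Y_0\cup Y_1$ is closed.

A linear functional $J$ on $\mathscr S(V)$ *has exponent $s$* if $J(g\phi)=|\chi(g)|^sJ(\phi)$. There are two examples that we need.

First, fix the components of $\varphi$ away from $p$, and take as its $p$-component the $K$-average of $\phi$. For $\mathrm{Re}(s)>1$, the resulting functional $\xi_l(\varphi,s)$ has exponent $s$. Indeed, $\widetilde\psi(s)\xi_l(\varphi,s)$ is a constant multiple of the adelic zeta integral of $|\chi(g)|^s\sum_{x\in L}(\Phi\otimes\varphi)(gx)$.

Second, let $Z(h,z)=\int_{\mathrm{GL}_4}h(m)|\det m|^zd^\times m$, continued analytically. Let $H\subset G$ be the stabilizer of the line through $f_1$. If $g\in H$ and $g_2f_1=cf_1$, then
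$$Z((g\phi)^\flat,z)=|\chi(g)|\,|c^3\det g_1\det g_2|^{4-z}Z(\phi^\flat,z).\tag{2.1}$$
The modulus character of $H$ is $|c^5/\det g_2|$. For $z=\frac73$, the factor in (2.1) is this character times $|\chi(g)|^{5/6}$. So $\int_KZ((k\phi)^\flat,\frac73)dk$, and hence $R_l$, has exponent $\frac56$.

**Definition (2.2)** *A function $\phi\in\mathscr S(V)$ is good if it is $K$-invariant and supported in $V_{\mathbb Z_p}$, $\widehat\phi$ vanishes on $Y_0$, and $\phi^\flat$ vanishes on singular matrices.*

**Proposition (2.3)** *For every $\phi\in\mathscr S(V)$ there are a good function $\phi'$ and a Laurent polynomial $Q_1(s)$ in $p^{-2s}$, with zeros only on the lines $\mathrm{Re}(s)=\frac45,\frac7{10}$, such that*
$$J(\phi')=(1-p^{2-2s})Q_1(s)J(\phi)$$
*for every $s$ and every functional $J$ of exponent $s$.*

*Proof.* Let $G^0=\mathrm{Ker}|\chi|$, and let $T$ be the generator of $G/G^0$ with $|\chi(T)|=p^{-2}$. Taking $G^0$-coinvariants is a right exact functor to $\mathbb C[T^{\pm1}]$-modules. We let $G$ act on functions on $V^*$ through the Fourier transform, and substitute $T=p^{-2s}$ when speaking of zeros.

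(1) Consider $Y_0$.

A $G$-stable stratum of tensors of rank $r\le3$ fibers over the Grassmannian of $r$-dimensional subspaces $W'\subset W$. Let $g$ act by 1 on $W'$ and on $U$, and by $p$ on a complement of $W'$. It fixes the fiber over $W'$ pointwise. It has determinant $p^{r(4-r)}$ on the tangent space of the Grassmannian, and $\chi(g)=p^{-10(4-r)}$. By Frobenius reciprocity, $g$ acts on the coinvariants of the Schwartz space of the stratum by the scalar
$$|\chi(g)|\,|p|^{r(4-r)}=|\chi(g)|^{1-r/10}.$$
So these coinvariants are killed by a polynomial whose zeros lie on $\mathrm{Re}(s)=1-r/10$. For $r=0$ we may take $1-p^2T$.

For $r=1$ there are two strata, on which the bivector has rank $r'=2$ or $4$. We apply the same argument to its $r'$-dimensional support in $U$. This gives a second polynomial, with zeros on $\mathrm{Re}(s)=1-r'/16$. It is coprime to the first, so the coinvariants vanish for $r=1$.

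Therefore the coinvariants of $\mathscr S(Y_0)$ are killed by a polynomial $Q(T)$ of the required form. Consequently the class of $Q(T)\phi$ is represented in $\mathcal C_1=\{\phi\mid\widehat\phi|_{Y_0}=0\}$.

(2) Consider $Y_1$.

Let $\mathcal C_0\subset\mathcal C_1$ consist of the $\phi$ such that $(g\phi)^\flat$ vanishes on singular matrices for all $g$. We claim that $\mathcal C_0$ surjects onto the coinvariants of $\mathcal C_1$.

If not, some non-zero $G^0$-invariant functional on $\mathcal C_1$ kills $\mathcal C_0$. Such functionals factor through the surjection $\mathcal C_1\to\mathscr S(Y_1)$, whose kernel lies in $\mathcal C_0$. The element $(1,\mathrm{diag}(p,p^{-1},\dots,p^{-1}))$ fixes a point of $Y_1$ and is not in $G^0$, so $Y_1$ has finitely many $G^0$-orbits. The space of these functionals is thus finite dimensional, and contains an eigenvector of $T$.

By Frobenius reciprocity and the uniqueness of Haar measure, this eigenvector is a multiple of
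$$\phi\mapsto\int_KZ\big(\widehat{(k\phi)^\flat},4-z\big)dk$$
for some $z$. Here the factor in (2.1) must be the modulus character of $H$ times a character of $G$. This forces $\mathrm{Re}(z)=\frac73$.

Let $h_0$ be the characteristic function of $\mathrm M_4(\mathbb Z_p)$, and let $L_p(z)=Z(h_0,z)=\prod_{j=0}^3(1-p^{j-z})^{-1}$. By Tamagawa's identity, a spherical Hecke operator $\mathcal T$ takes $h_0$ to the characteristic function of $\mathrm{GL}_4(\mathbb Z_p)$. It multiplies $Z(\cdot,z)$ by $L_p(z)^{-1}$. Its conjugate $\mathcal T'$ under the Fourier transform is a Hecke operator which multiplies $Z(\cdot,z)$ by $L_p(4-z)^{-1}$. These operators commute. So $h=\mathcal T\mathcal T'h_0$ is its own Fourier transform, is supported on invertible matrices, and satisfies $Z(h,4-z)=L_p(z)^{-1}\neq0$.

There is a $K$-invariant $\phi\in\mathcal C_1$ with $\phi^\flat=h$. It lies in $\mathcal C_0$ and is not killed by our functional. This contradiction proves the claim.

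Finally we average a representative in $\mathcal C_0$ over $K$, and dilate it so that its support is integral. The dilation multiplies $Q$ by a power of $T$.

Q.E.D.

From now until the end of Proposition (7.2), we assume that $\varphi=\varphi_p\otimes\varphi^p$ with $\varphi_p$ good.

## §3 The Siegel set

Put $\sigma_{kij}=1+\alpha_k+\beta_i+\beta_j$. We write $a_{ij},b_{ij},c_{ij},d_{ij}$ for these functions of $t$ when $k=1,2,3,4$. If $\Phi(\lambda^{-1}gx)\ne0$, then $x_{kij}\ll\lambda^{\sigma_{kij}}$. So the number of contributing points, multiplied by the measure, has exponent at most
$$E(t)=\sum\sigma_{kij}^+-2\rho=40+\Sigma-2\rho,\qquad\text{where }\Sigma=\sum\sigma_{kij}^-.$$

There are seven triples with $k+i+j=8$. By Lemma 10 of [4], $x\notin L$ if, for one of these triples, $x_{k'i'j'}=0$ whenever $k'\le k$, $i'\le i$, $j'\le j$. Hence $\Theta_L(g)=0$ unless $t(g)$ is within $O(1/\log\lambda)$ of
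$$\Pi=\{t\mid a_{25},a_{34},b_{15},b_{24},c_{14},c_{23},d_{13}\ge0\}.$$
These seven functions have sum $7-\alpha_4-\beta_5$, so $\Pi$ is compact. Let
$$\Pi_0=\{t\in\Pi\mid E(t)\ge\tfrac{100}3\},\qquad\Lambda=[0,4,3;4,3,6,4].$$
The point $t_*$ with $\alpha=0$ and $\beta=\beta_*=(-\frac43,\frac13,\frac13,\frac13,\frac13)$ belongs to $\Pi_0$.

**Lemma (3.1)** *Let $t\in\Pi_0$.*

(1) *Either $a_{23}>0$ or $b_{12}>0$.*

(2) *$\Lambda(t)\le\frac{20}3$, and equality implies $E(t)=\frac{100}3$.*

(3) *$\beta_1\ge-\frac43$, and equality implies $E(t)=\frac{100}3$. Also $\alpha_1+\alpha_2\ge-\frac52$.*

*Proof.* Only the thirteen functions with $k+i+j\le7$ can be negative on $\Pi$. If $x\le y$, $x\le z$ and $y+z\ge x$, then $y^-+z^-\le x^-$. We denote this inequality by $(y,z\mid x)$. In each use below, $y+z-x$ is one of the seven functions defining $\Pi$.

Suppose that $a_{23},b_{12}\le0$. We use $(b_{13},d_{12}\mid b_{12})$, $(b_{23},c_{12}\mid b_{12})$ and $(a_{14},c_{13}\mid a_{13})$. The definition of $\Pi$ also gives
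$$a_{15}^-\le\min(q_1,r_1),\qquad a_{24}^-\le\min(r_2,r_4),\qquad b_{14}^-\le\min(q_2,r_4).$$
Bounding each minimum by the mean, we get
$$\Sigma\le-a_{12}-2a_{13}-a_{23}-3b_{12}+[\tfrac12,\tfrac12,0;\tfrac12,\tfrac12,0,1]=-7+[\tfrac{11}4,4,\tfrac74;\tfrac{37}{10},\tfrac{59}{10},\tfrac{28}5,\tfrac{19}5].$$
Thus $E\le33$, which proves (1).

Suppose that $a_{23}>0$ and $b_{13}<0$. We use $(b_{13},d_{12}\mid b_{12})$, $(b_{14},c_{12}\mid b_{12})$, $(a_{14},c_{13}\mid a_{13})$ and $a_{15}^-\le q_1$. Then
$$\Sigma\le-6b_{13}+4q_1+4r_2<-\tfrac{20}3b_{13}+4q_1+4r_2=-\tfrac{20}3+[\tfrac73,\tfrac{10}3,\tfrac53;4,\tfrac{16}3,\tfrac{16}3,\tfrac83].$$
Thus $E<\frac{100}3$, and this case does not occur.

Two cases remain. If $b_{12}>0$, we use $(a_{13},a_{24}\mid a_{12})$, $(a_{14},a_{23}\mid a_{12})$ and $a_{15}^-\le a_{12}^-$. If $a_{23}>0$ and $b_{13}\ge0$, we use $(a_{13},d_{12}\mid a_{12})$, $(a_{14},c_{12}\mid a_{12})$ and $(a_{15},b_{12}\mid a_{12})$. In both cases $\Sigma\le4a_{12}^-$. Therefore
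$$E\le\max\big(40-2\rho,\ 36-[0,2,2;\tfrac85,\tfrac65,\tfrac{14}5,\tfrac{12}5]\big)\le\max(40-\Lambda,\ 36-\tfrac25\Lambda),$$
which proves (2).

Statement (3) follows from $-\beta_1\le\Lambda/5$, $-\beta_1-\beta_3\le3\Lambda/20$, and
$$0\le a_{25}+a_{34}+b_{15}+b_{24}=4+2(\alpha_1+\alpha_2)-\beta_1-\beta_3.$$

Q.E.D.

Let $\eta>0$ be a small constant, and let $\mathcal R$ be the set of $g\in\mathcal D$ with $t(g)$ within distance $\eta$ of $\Pi_0$. In exponents, $o(1)$ means a quantity which is arbitrarily small when $\eta$ is small and $\lambda$ is large. We call a quantity *negligible* if it is $O(\lambda^{100/3-\delta'})$ with $\delta'>0$ depending only on $\eta$. By compactness,
$$\int_{\mathcal D\setminus\mathcal R}|\Theta_L|\,dg\ \text{ is negligible.}\tag{3.2}$$
By Lemma (3.1)(1), there is an absolute constant $c>0$ such that, for small $\eta$,
$$\max(a_{23},b_{12})\ge c\quad\text{on }\mathcal R.\tag{3.3}$$

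## §4 Reducible rings of large index

**Proposition (4.1)** *For $1\le Y\le X$, the number of $\Gamma$-orbits of reducible $x\in V_{\mathbb Z}$ with $|P(x)|\le X$ and $|D_x|\le Y$ is $O(X^{1/2+\epsilon}Y^{1/2})$.*

*Proof.* Let $A$ be an étale quintic algebra, and let $x_A\in V_{\mathbb Z}$ represent its maximal order. In this proof $p$ denotes an arbitrary prime. Put
$$\eta_p(A)=\sum_g|\chi(g)|_p^{1/2+\epsilon},$$
where $g$ runs over $G_{\mathbb Z_p}\backslash G_{\mathbb Q_p}$, modulo the kernel of the action, subject to $gx_A\in V_{\mathbb Z_p}$ and $|\chi(g)|_p\le1$. The orbit of an integral point $gx_A$, $g\in G_{\mathbb Q}$, is determined by the local cosets of $g$. So the number of orbits with algebra $A$ and $|P|\le X$ is at most
$$(X/|D_A|)^{1/2+\epsilon}\prod_p\eta_p(A).\tag{4.2}$$

(1) Consider the local factors.

By the Cartan decomposition, double cosets are indexed by non-decreasing integral vectors $t=(\alpha,\beta)$, modulo $(-2,\dots,-2;1,\dots,1)$. The corresponding diagonal element multiplies $x_{kij}$ by $p^{\gamma_{kij}}$, where $\gamma_{kij}=\alpha_k+\beta_i+\beta_j$. Put $N=\sum\gamma_{kij}$, which is the valuation of $\chi$, and put $d=\mathrm{ord}_pD_A$.

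The double coset contains $O(p^{2\rho(t)})$ cosets. The Jacobian of the orbit map is a constant multiple of $P$, so $G_{\mathbb Z_p}x_A$ has measure $\gg p^{-d}$. The points of $V_{\mathbb Z_p}$ which remain integral under the diagonal element have measure $p^{-\sum\gamma^-}$. Hence $t$ contributes $O(p^{d-\kappa(t)-\epsilon N})$ to $\eta_p(A)$, where
$$\kappa(t)=\tfrac12\sum|\gamma_{kij}|-2\rho(t).$$

The twenty $\gamma_{kij}$ with $k+i+j\ge9$ have sum $(2,4,6,8)\cdot\alpha+(3,6,8,10,13)\cdot\beta$, which equals $N/2+2\rho+\beta_5-\beta_1$. It follows that
$$\kappa(t)=\beta_5-\beta_1+\sum_{k+i+j\ge9}\gamma_{kij}^-+\sum_{k+i+j\le8}\gamma_{kij}^+.$$
If $\beta$ is constant and $t\ne0$, then $\kappa\ge2$, since each $k$ occurs at least twice in each sum. The same formula shows that $\kappa(t)\gg\|t\|$.

Suppose that $\kappa=1$, and normalize $\beta_1=0$. Then $\beta_5=1$ and both sums vanish. Comparing $\gamma_{215}$ with $\gamma_{234}$, and $\gamma_{323}$ with $\gamma_{315}$, gives $\beta_4=1$ and $\beta_2=0$. The vanishing of the sums then determines $\alpha$, and $t$ is one of
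$$(-1,-1,-1,0;\,0,0,0,1,1),\qquad(-2,-1,-1,-1;\,0,0,1,1,1).$$
These have $N=2$ and $N=-2$, so only the first occurs.

For this $t$, integrality means that $x(e_1),x(e_2),x(e_3)$ vanish modulo $p$ on $\langle f_1,f_2,f_3\rangle$. The polynomial $P$ is not identically zero on this linear space, because $\omega_1,\omega_2,\omega_3$ in (1.1) vanish on $\{u=u'\}$. So when $d\ge1$, the additional condition $p\mid P(x)$ saves a factor $p$. We conclude that
$$\eta_p(A)=1+O(p^{-1-2\epsilon})\quad(d=0),\qquad\eta_p(A)\ll\max(1,p^{d-2})\quad(d\ge1).$$
If $A$ is not a field, then $d\le3$ for $p>5$, and $d$ is bounded for $p\le5$. Hence $\prod_p\eta_p(A)\ll|D_A|^\epsilon q(A)$, where $q(A)$ is the product of the primes $p>5$ with $d=3$.

(2) Consider the sum over $A$.

We claim that there are $O(Y^{1+\epsilon}/q^2)$ algebras $A$, other than fields, with $|D_A|\le Y$ and $q(A)=q$. For $q=1$ this holds because there are $O(Y^{1+\epsilon})$ fields of degree at most 4 and discriminant at most $Y$ in absolute value (see [2]). For $q>1$, the algebra $A$ has a cubic or quartic factor which is totally ramified at all primes dividing $q$. It suffices to prove the bound for this factor.

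For $S_3$-cubic and $S_4$-quartic fields, the bound is Theorems 4.1 and 4.2 of [18], which go back to Datskovsky–Wright and to [2]. Cyclic cubic fields have conductor divisible by $q$, so their number is $O(Y^{1/2+\epsilon}/q)$, with $q\le Y^{1/2}$. Any other quartic field in question has a 4-cycle in its Galois group. It therefore has a quadratic subfield $F$ with $q\mid D_F$. By class field theory and genus theory, $F$ has $O(Y^{1+\epsilon}/D_F^2)$ quadratic extensions of absolute discriminant at most $Y$. Summing over $F$ proves the claim.

Thus $\sum_{|D_A|\le Y}q(A)\ll Y^{1+\epsilon}$. The proposition follows by summing (4.2) dyadically.

Q.E.D.

## §5 Reducible points in $\mathcal R$

The reducible points are too numerous to be discarded by counting them, even in the compact part of $\mathcal D$. We need the cancellation supplied by §2.

**Proposition (5.1)** *If $\eta$ is small, then $\int_{\mathcal R}|\Theta_{V_{\mathbb Q}}-\Theta_L|\,dg$ is negligible.*

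For primitive vectors $v\in W_{\mathbb Z}$ and $u\in U_{\mathbb Z}$, taken up to sign, we define
$$L_v=\{x\in V^{\rm ss}_{\mathbb Q}\mid\mathrm{rank}\,x(v)=2\},\qquad L^u=\{x\in V^{\rm ss}_{\mathbb Q}\mid w\mapsto x(w)(u,\cdot)\text{ has rank}\le2\}.$$
The condition $x\in L_v$ says that $v$ is one of the five points of $x$.

If $x\in L^u$, then on the kernel of $w\mapsto x(w)(u,\cdot)$ the Pfaffian is a scalar quadratic form times $u$. So this kernel is the plane spanned by two of the five points. Conversely, two of the points $v_1,v_2$ determine $u$ as the line through $x(v_1)\wedge x(v_2)\ne0$. Thus the sets $L^u$ containing $x$ correspond to the Galois-stable pairs among its five points.

**Lemma (5.2)** *Let $g\in\mathcal R$. Let $x\in V_{\mathbb Z}$ be reducible, with $\Phi(\lambda^{-1}gx)\ne0$ and $|D_x|>\lambda^{80/3-\eta}$. If $\lambda$ is large, then $x$ lies in exactly one of the sets $L_v$, $L^u$. Moreover $|v|\le\lambda^{5/3+\eta}$ in the first case, and $|u|\le\lambda^{-4/3+\eta}$ in the second.*

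*Proof.* Since $\lambda^{-1}gx$ stays in a compact subset of $V^{\rm ss}_{\mathbb R}$, the five points are in uniformly general position for the norm $|\cdot|$. They determine the Minkowski norm on $R_x/\mathbb Z$ up to a scalar, and the covolume for that norm is $\asymp\lambda^{20}$. So the Minkowski norm is $\asymp\lambda^5|\cdot|$.

For a rational subspace $\ell\subset W$, let $H(\ell)$ be the covolume of $\ell\cap W_{\mathbb Z}$ for $|\cdot|$. If $A_x=A_1\times\dots\times A_r$, the identities of the factors span a subspace $\ell\subset W$ of dimension $r-1$. The lattice $W_{\mathbb Z}/(\ell\cap W_{\mathbb Z})$ embeds in $\bigoplus\mathcal O_{A_j}/\mathbb Z$. Hence
$$|D_x|^{1/2}\ll\lambda^{5(5-r)}/H(\ell).$$
If $r=3$, then $H(\ell)\gg\lambda^{\alpha_1+\alpha_2}$, and Lemma (3.1)(3) gives $|D_x|\ll\lambda^{25+o(1)}$. This is excluded, so $A_x$ is a product of exactly two fields, which proves the first statement. If one factor is $\mathbb Q$, we get $|D_x|^{1/2}\ll\lambda^{15}/|v|$, and the bound for $|v|$ follows.

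Suppose that $A_x=K_2\times K_3$, with $[K_j:\mathbb Q]=j$. Now let $\ell$ be the plane which is the image of $K_2$. Since $W/\ell=K_3/\mathbb Q$, we have $|D_{K_3}|^{1/2}\ll\lambda^{10}/H(\ell)$. On $\ell$ the Pfaffian equals $q(w)u$, where $q$ is an integral binary quadratic form with splitting field $K_2$. From $|q(w)||u|\ll\lambda^2|w|^2$ we get $|D_{K_2}|^{1/2}\ll\lambda^2H(\ell)/|u|$. Therefore $|D_x|^{1/2}\ll\lambda^{12}/|u|$, and the bound for $|u|$ follows.

Q.E.D.

Next we prove an inequality which will control the sets $L_v$. For $\tau\in\mathbb R^4$ with $\sum\tau_k=4$, put
$$\nu=\max\Big(\sum_{i=1}^5(\tau_1+2\beta_i)^+,\ \sum_{i=1}^4(\tau_1+\beta_i+\beta_5)^+\Big),$$
$$f(\beta,\tau)=36-6\tau_1+\nu-2(\tau_4-\tau_2)-2\rho(0,\beta)+\sum_{k\ge2}\sum_{i<j}(\tau_k+\beta_i+\beta_j)^-.$$

**Lemma (5.3)** *Suppose that $(\alpha,\beta)\in\Pi_0$ and*
$$\tau_1\le\tfrac83,\quad\tau_2\le\tau_3\le\tau_4\le1+\alpha_4,\quad\tau_4\le-\beta_1-\beta_2,\quad\tau_3\le-\beta_1-\beta_3.\tag{5.4}$$
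*Then $f<\frac{100}3$, unless $\beta=\beta_*$ and $\tau=\tau_*=(\frac83,\frac49,\frac49,\frac49)$.*

*Proof.* By Lemma (3.1)(2), $\beta$ lies in the simplex $4r_1+3r_2+6r_3+4r_4\le\frac{20}3$. Let $h_1,h_2$ be the affine functions on this simplex which equal $\frac49$ at the origin, and equal $-\beta_1-\beta_2$ and $-\beta_1-\beta_3$ respectively at the other vertices. Then $h_1\ge h_2\ge\frac49$, $\tau_4\le h_1$ and $\tau_3\le h_2$. So $(\tau_2,\tau_3,\tau_4)$ is in the convex hull of
$$(\tfrac49,\tfrac49,\tfrac49),\quad(\tfrac43-2h_2,h_2,h_2),\quad(\tfrac43-h_1-h_2,h_2,h_1),$$
$$(\tfrac23-\tfrac{h_1}2,\tfrac23-\tfrac{h_1}2,h_1),\quad(h_2,h_2,h_2),\quad(h_2,h_2,h_1).$$
These points depend affinely on $\beta$, and $f$ is convex. It therefore suffices to evaluate $f$ at these points over the vertices of the simplex. The table lists $9(\tau_2,\tau_3,\tau_4)$, followed by $9f$.

| $9\beta$ | | | | |
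|---|---|---|---|---|
| $(0,0,0,0,0)$ | $(4,4,4)$: **300** | | | |
| $(-12,3,3,3,3)$ | $(4,4,4)$: **300** | $(-6,9,9)$: 270 | $(\frac32,\frac32,9)$: 285 | $(9,9,9)$: 270 |
| $(-12,-12,8,8,8)$ | $(4,4,4)$: 240 | $(-16,4,24)$: 280 | $(-6,-6,24)$: **300** | $(4,4,24)$: 240 |
| $(-4,-4,-4,6,6)$ | $(4,4,4)$: 276 | $(-4,8,8)$: 264 | $(2,2,8)$: 264 | $(8,8,8)$: 258 |
| $(-3,-3,-3,-3,12)$ | $(4,4,4)$: 288 | $(0,6,6)$: 276 | $(3,3,6)$: 282 | $(6,6,6)$: 264 |

Thus $f\le\frac{100}3$. A point of equality is a convex combination of the three bold entries, and each convex summand of $f$ must be affine on the hull of the entries used. At these entries, the signs of $(\tau_3+\beta_1+\beta_3,\ \tau_4+\beta_1+\beta_3)$ are strictly $(+,+)$, $(-,-)$ and $(-,+)$. So only one entry can be used.

The first entry violates $\tau_4\le-\beta_1-\beta_2$. At the third, Lemma (3.1)(2) gives $q_2=q_3=0$. Then $a_{25}\ge0$ gives $\alpha_4\le\frac5{27}$, which violates $\tau_4\le1+\alpha_4$. The second entry is $(\beta_*,\tau_*)$.

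Q.E.D.

*Proof of Proposition (5.1).* Each orbit contributes $O(1)$ to the integral. By Proposition (4.1), the reducible points with $|D_x|\le\lambda^{80/3-\eta}$ are therefore negligible in absolute value. Each of them lies in at most 15 of the sets $L_v,L^u$. By Lemma (5.2), it suffices to show that
$$\sum_{|u|\le\lambda^{-4/3+\eta}}|\Theta_{L^u}|\qquad\text{and}\qquad\sum_{|v|\le\lambda^{5/3+\eta}}|\Theta_{L_v}|$$
have negligible integrals over $\mathcal R$.

(1) Consider $L^u$.

If the first sum is non-empty, Lemma (3.1)(3) and compactness give $\beta_1=-\frac43+o(1)$ and $E(t)\le\frac{100}3+o(1)$. There are $\lambda^{o(1)}$ vectors $u$. Each of them extends to a basis of $U_{\mathbb Z}$ with lengths $\lambda^{\beta_j+o(1)}$. So, at the cost of $o(1)$ in the exponents, we may assume that $u=f_1$. The condition is then $\mathrm{rank}\,m(x)\le2$. We use (3.3).

If $a_{23}\ge c$, we fix $m$ and apply Poisson summation in the other 24 coordinates. The non-zero frequencies contribute $O(\lambda^{-\infty})$. The zero frequency has the factor $\varphi^\flat(m)=0$.

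If $b_{12}\ge c$, the twelve entries of $m$ with $k\ge2$ range over intervals of length at least $\lambda^{c-o(1)}$. They satisfy a non-trivial polynomial equation, namely the vanishing of a $3\times3$ minor. So the contribution has exponent at most $\frac{100}3-c+o(1)$.

(2) Consider $L_v$.

Write $|v|=\lambda^{\tau_1-1}$. Let the successive minima of $W_{\mathbb Z}/\mathbb Zv$ be $\asymp\lambda^{\tau_k-1}$ for $k=2,3,4$, with $\sum\tau_k=4$. Then $\tau_4\le1+\alpha_4+o(1)$, so $\tau$ is bounded.

Fix the form $\omega=x(v)$. Then $x$ runs over a coset of $\mathrm{Hom}(W/\mathbb Qv,\wedge^2U^*)$, and we apply Poisson summation to this coset. The frequencies are tensors $y\in(W/\mathbb Qv)\otimes\wedge^2U$. The $p$-adic factor of the term at $y$ is an integral of $\widehat\varphi_p$, against a character, over the inverse image of $y$ in $V^*$. If $y$ has rank at most 2, this inverse image lies in $Y_0$, and the term vanishes.

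In reduced bases, the frequencies having a non-zero coordinate $y_{kij}$ with $\tau_k+\beta_i+\beta_j>\eta$ contribute $O(\lambda^{-\infty})$. If $\tau_4+\beta_1+\beta_2>\eta$, all remaining $y$ have $y_4=0$. If $\tau_3+\beta_1+\beta_3>\eta$, all remaining $y$ have $y_3,y_4\in\mathbb Q\,f_1\wedge f_2$. In both cases their rank is at most 2. So we may assume that (5.4) holds up to $o(1)$.

In this range we count points. We can write $\omega=z_1\wedge z_2$ with $z_1,z_2\in U^*_{\mathbb Z}$, $|z_1|\le|z_2|$ and $|z_1||z_2|\ll\lambda^{\tau_1}$. Suppose that $|z_1|\asymp\lambda^a$, where $-\beta_5\le a\le\tau_1/2$. Since $z_2$ matters only modulo $z_1$, the number of such $\omega$ has exponent at most
$$\sum_i(a+\beta_i)^++\sum_i(\tau_1-a+\beta_i)^+-(\tau_1-2a).$$
This is convex in $a$, and its values at the endpoints are at most $\nu$. For each $\omega$, the number of $x$ has exponent at most
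$$\sum_{k\ge2}\sum_{i<j}(\tau_k+\beta_i+\beta_j)^+=40-10\tau_1+\sum_{k\ge2}\sum_{i<j}(\tau_k+\beta_i+\beta_j)^-.\tag{5.5}$$
By (1.3), the measure of the pairs $(g,v)$ with given $(\beta,\tau)$ has exponent at most $4(\tau_1-1)-2(\tau_4-\tau_2)-2\rho(0,\beta)$. These three exponents add up to $f$. By Lemma (5.3) and compactness, the contribution from outside any fixed neighborhood of $(\beta_*,\tau_*)$ is negligible when $\eta$ is small.

(3) Consider a small neighborhood of $(\beta_*,\tau_*)$.

Here we count in a different order. We give the exponents at the point itself, since they vary continuously. By Lemma (3.1), $E(t)=\frac{100}3$ and $q_2=q_3=0$. Also $a_{23}=a_{25}\ge0$, so $\alpha_4\le\frac59$. The 24 numbers $\sigma_{kij}$ with $i\ge2$ are non-negative and have sum 40. Hence the number of matrices $m(x)$, multiplied by the measure of $g$, has exponent $-\frac{20}3$. The number of $v$ has exponent $\frac{20}3$.

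The first row of $\omega$ is determined by $m$ and $v$. If this row is zero, then $m$ factors through $W/\mathbb Qv$, and its entries in reduced bases are $O(\lambda^{-5/9})$. Then $m=0$ and $x$ is singular.

If the row is non-zero, the form $\omega$ of rank 2 is determined by three further entries, each $O(\lambda^{10/3})$. Finally, (5.5) equals 20. The total exponent is $-\frac{20}3+\frac{20}3+10+20=30<\frac{100}3$.

Q.E.D.

## §6 A period of the Segre cubic

Define a cubic form $F_x$ on $U$ by
$$x(e_1)(u,\cdot)\wedge\dots\wedge x(e_4)(u,\cdot)=F_x(u)\,\iota_u(f_1^*\wedge\dots\wedge f_5^*).$$
Then $F_x(f_1)=\det m(x)$ and $F_{gx}(u)=(\det g_1\det g_2)^{-1}F_x(g_2^{-1}u)$. Expanding the determinant for (1.1) gives
$$\pm F_{x_0}=u_1u_2u_3-u_1'u_2'u_3'.$$
This defines the Segre cubic, whose singularities are ten ordinary double points. So for $x\in V_l$, the integral $I_x(a)=\int_{S^4}|F_x(u)|^{-a}du$ continues meromorphically in $a$, locally uniformly in $x$, with poles only at positive integers.

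**Proposition (6.1)** *For $x\in V_l$, we have $I_x(\frac53)=-6\pi\,3^{(3-l)/2}B^2\,|P(x)|^{-1/6}$.*

*Proof.* (1) We first put $F_x$ in normal form at a node.

Let $\varrho=\mathbf e(\frac13)$. Over $\mathbb C$, substitute
$$u_j=\tfrac\theta3+\varrho^jY_{12}+\varrho^{-j}Y_{21},\qquad u_j'=\tfrac\theta3+\varrho^jY_{11}+\varrho^{-j}Y_{22}.$$
Then, up to sign, $F=F_{x_0}$ has the form
$$F=\theta\det Y+C(Y),\qquad C(\mathbf a\,{}^t\mathbf b)=C_1(\mathbf a)C_2(\mathbf b),\qquad|du|=\kappa\,|d\theta\,dY|.\tag{6.2}$$
Here $C_1=a_2^3-a_1^3$, $C_2=b_1^3-b_2^3$ and $\kappa=3$. Thus $x=x_0$ satisfies
$$\kappa\,|\mathrm{Disc}\,C_1\cdot\mathrm{Disc}\,C_2|^{-1/6}=|P(x)|^{-1/6}.\tag{6.3}$$
For a given node, the left side is independent of the choice of coordinates of the form (6.2). Under $g\in G_{\mathbb C}$, both sides are multiplied by $|\det g_1|^{5/3}|\det g_2|^{8/3}$. So (6.3) holds for every $x=gx_0$, at the corresponding node.

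The cubic $F_{x_0}=0$ contains the six planes $u_j'=u_{\pi(j)}$, $\pi\in S_3$, through this node. The odd permutations give the roots of $C_1$, and the even ones give the roots of $C_2$. Interchanging $u$ and $u'$ induces the permutation $(45)$ of the five points, and fixes one even and three odd planes. Interchanging the indices 1 and 2 induces $(12)(45)$, and fixes one plane of each parity.

For $x\in V_l$, we can write $x=gx_0$ so that complex conjugation acts on the five points as $1$, $(45)$ or $(12)(45)$, according as $l=0,1,2$. Then the node is real, and each ruling of $\det Y=0$ contains a real line. So (6.2) can be achieved over $\mathbb R$, and exactly $l$ of the forms $C_1,C_2$ have negative discriminant.

For a real binary cubic, $\int_{\mathbb R}|C_j(1,t)|^{-2/3}dt$ equals $3B|\mathrm{Disc}|^{-1/6}$ or $\sqrt3B|\mathrm{Disc}|^{-1/6}$, according as the discriminant is positive or negative (see [1]). It is enough to check this for $t(1-t)$ and $1+t^3$. Therefore
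$$\Omega:=\kappa\iint|C_1(1,t)C_2(1,t')|^{-2/3}dt\,dt'=3^{2-l/2}B^2|P(x)|^{-1/6}.$$

(2) We now relate $I_x(\frac53)$ to $\Omega$.

Let $\Psi=\Psi_0(\theta)\Psi_1(Y)$, where $\Psi_0,\Psi_1$ are even Schwartz functions with value 1 at the origin, and $\widehat\Psi_0,\Psi_1$ have compact support. Let $d\mu_b=dY/d(\det Y)$ be the natural measure on $\det Y=b$. Integrating over $\theta$ gives
$$\int\mathbf e(F(u))\Psi(\epsilon u)du=\kappa\int\widehat\Psi_0(b)\int\mathbf e(C(Y))\Psi_1(\epsilon Y)\,d\mu_{\epsilon b}\,db.$$

Decompose the inner integral smoothly into a bounded part and dyadic shells $\|Y\|\asymp R$. On the cone $\det Y=0$ minus the origin, $C$ is critical only where $C_1=C_2=0$, and its Hessian has rank 2 there. Rescale a shell to size 1. Stationary phase in two variables then bounds it by $O(R^2\cdot R^{-3})$, uniformly for small $\epsilon b$. Also $\mu_b$ is weakly continuous at $b=0$. By dominated convergence, the limits
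$$J=\lim_{\epsilon\to0}\int\mathbf e(F(u))\Psi(\epsilon u)du=\lim_{\epsilon\to0}\kappa\int\mathbf e(C(Y))\Psi_1(\epsilon Y)d\mu_0$$
exist and are equal.

Put $\gamma(a)=2(2\pi)^{-a}\Gamma(a)\cos\frac{\pi a}2$. For $0<a<1$,
$$\int_0^\infty T^{a-1}\int\mathbf e(TF)\Psi\,du\,dT=\tfrac12\gamma(a)\int|F|^{-a}\Psi\,du.$$
The inner integral on the left is $(J+o(1))T^{-5/3}$ as $T\to\infty$. So the identity continues to $a<\frac53$. Using polar coordinates on the right and comparing the two sides as $a\to\frac53$, we get $J=\frac16\gamma(\frac53)I_x(\frac53)$.

On the cone, write $Y=r\,{}^t(1,t)(1,t')$, so that $d\mu_0=|r|\,dr\,dt\,dt'$. The same argument at $a=\frac23$ gives $J=\frac13\gamma(\frac23)\Omega$. Since $\gamma(\frac23)/\gamma(\frac53)=-\sqrt3\pi$, we obtain $I_x(\frac53)=-2\sqrt3\pi\,\Omega$.

Q.E.D.

## §7 The poles

By Poisson summation, $\Theta_{V_{\mathbb Q}}(g)=\lambda^{40}\sum_{y\in V^*_{\mathbb Q}}\widehat\varphi(y)\widehat\Phi(\lambda gy)$. Let $M(g)$ be the part of this sum with $y\in Y_1$.

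On $\mathcal R$, the terms having a non-zero coordinate $y_{kij}$ with $\sigma_{kij}\ge c$ contribute $O(\lambda^{-\infty})$ in absolute value. By (3.3), every other $y$ lies in $e_1\otimes\wedge^2U$ or in $W\otimes(f_1\wedge U)$, and hence in $Y_0\cup Y_1$. Since $\widehat\varphi$ vanishes on $Y_0$,
$$\Theta_{V_{\mathbb Q}}=M+O(\lambda^{-\infty})\quad\text{on }\mathcal R.\tag{7.1}$$

**Proposition (7.2)** *The integral of $|M|$ over $\mathcal D\setminus\mathcal R$ is negligible, and*
$$\int_{\mathcal D}M\,dg=R_l(\varphi)\widetilde\psi(\tfrac56)\lambda^{100/3}.$$

*Proof.* We group the $y\in Y_1$ according to the primitive vector $\pm u$ with $y\in W\otimes(u\wedge U)$. Put $\mu=\lambda|u|^{3/4}$. Let $g'$ be the pair consisting of $W_{\mathbb Z}$ and the rescaled lattice $U_{\mathbb Z}/\mathbb Zu$. Then $M=\lambda^{40}\sum_{\pm u}\vartheta(\mu,g')$, where
$$\vartheta(\mu,g')=\sum_{y\in\mathrm M_4(\mathbb Q)}\widehat{\varphi^\flat}(y)\widehat{\Phi^\flat}(\mu g'y)=\mu^{-16}\sum_{m\in\mathrm M_4(\mathbb Q)}\varphi^\flat(m)\Phi^\flat(\mu^{-1}g'm).$$

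Because $\varphi_p$ is good, both sums run over invertible matrices in a fixed lattice. For large $A$, the integral of $\sum_{\det m\ne0}\|g'm\|^{-A}$ over either component of $g'$ is finite and independent of the other component, as one sees by unfolding. Hence, for any set $S$ defined by a condition on one component,
$$\int_S|\vartheta(\mu,g')|dg'\ll_A\mathrm{vol}(S)\min(\mu^A,\mu^{-A}).\tag{7.3}$$
So (1.3) applies, with absolute convergence, and gives
$$\int_{\mathcal D}M\,dg=\lambda^{100/3}\,\frac{2\,\mathrm{vol}(S^4)}{3\zeta(5)}\int_0^\infty\mu^{20/3}\int\vartheta(\mu,g')\,dg'\,d^\times\mu.\tag{7.4}$$

If $\mu$ and all successive minima of $g'$ lie in $[\lambda^{-\eta'},\lambda^{\eta'}]$, then $t(g)=t_*+O(\eta')$. So $g\in\mathcal R$ if $\eta'$ is a small enough multiple of $\eta$. Lattices with a minimum outside this interval have measure $O(\lambda^{-\eta'})$. The first statement now follows from (7.3).

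For $\mathrm{Re}(z)$ large, unfolding gives
$$4\int_0^\infty\mu^{16-4z}\int\vartheta\,dg'\,d^\times\mu=\frac{\zeta(\varphi^\flat,z)}{\zeta(2)\zeta(3)\zeta(4)}\int\Phi^\flat(m)|\det m|^{z-4}dm.$$
The denominator is the volume of $\mathrm{SL}_4(\mathbb R)/\mathrm{SL}_4(\mathbb Z)$ for the measure $dm/d(\det m)$. The left side is entire by (7.3). Since $\Phi$ is $\mathrm{SO}(5)$-invariant, the last integral equals $\mathrm{vol}(S^4)^{-1}\int\Phi(x)I_x(4-z)dx$. Continuing to $z=\frac73$, we find that (7.4) equals
$$\lambda^{100/3}\,\frac{\zeta(\varphi^\flat,\frac73)}{6\,\zeta(2)\zeta(3)\zeta(4)\zeta(5)}\int\Phi(x)I_x(\tfrac53)\,dx.$$
Proposition (6.1) and (1.2) complete the proof.

Q.E.D.

*Proof of Theorem (0.1).* Fix a sufficiently small absolute constant $\eta$. Suppose that $\varphi'$ has a good component. By (3.2), Proposition (5.1), (7.1) and Proposition (7.2), its theta series satisfies
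$$\int_{G^1/\Gamma}\Theta_L\,dg=R_l(\varphi')\widetilde\psi(\tfrac56)X^{5/6}+O(X^{5/6-2\delta})$$
with an absolute $\delta>0$. We may assume that $2\delta<\frac1{30}$. The left side vanishes for small $X$, and its Mellin transform is $\widetilde\psi(s)\xi_l(\varphi',s)$. Hence
$$\widetilde\psi(s)\xi_l(\varphi',s)-\frac{R_l(\varphi')\widetilde\psi(\frac56)}{s-\frac56}\tag{7.5}$$
is holomorphic for $\mathrm{Re}(s)>\frac56-2\delta$, and is bounded in closed vertical strips there.

Now let $\varphi$ be arbitrary, and choose $p\nmid n$. Proposition (2.3) gives such a $\varphi'$ with
$$\xi_l(\varphi',s)=Q(s)\xi_l(\varphi,s),\qquad R_l(\varphi')=Q(\tfrac56)R_l(\varphi),$$
where $Q(s)=(1-p^{2-2s})Q_1(s)$. In our half-plane, $Q$ vanishes only at the points $1+\pi i\mathbb Z/\log p$, and these zeros are simple. Since $\psi$ is arbitrary, $\xi_l(\varphi,s)$ continues meromorphically and has residue $R_l(\varphi)$ at $\frac56$.

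Using two different primes $p$, we see that the only other possible pole is a simple pole at $s=1$. Its residue is $c_l\overline\varphi$, because the count with weight $\varphi$ up to $X$ is $c_l\overline\varphi X+o(X)$ by Theorem 6 and §2.7 of [4].

Finally, apply (7.5) to the functions $(t\frac d{dt})^j\psi$. This shows that $\widetilde\psi(s)Q(s)\xi_l(\varphi,s)$ decreases rapidly in vertical strips. The periodic function $Q$ is bounded away from zero on $\mathrm{Re}(s)=\frac56-\delta$ and on a sequence of horizontal segments tending to infinity. So we may move the Mellin inversion integral to that line, which gives the asymptotic formula.

Q.E.D.

*Proof of Corollary (0.2).* Under the assumption, $\xi_l(\varphi,s)$ is the sum over all non-singular orbits. Both $P^*(\partial)\Phi$ and its Fourier transform vanish on the singular sets, where $P^*$ is the relative invariant of $V^*$. Poisson summation for this function, as in [12], together with the convergence proved in [20], shows that $b(s-2)\xi_l(\varphi,s)$ is entire. It also shows that its product with any $\widetilde\psi(s)$ is bounded, and hence rapidly decreasing, in vertical strips.

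Here $b$ is the $b$-function of $P$, computed by Ozeki and Yano (see the table in [9]). The zeros of $b(s-2)$ with $\mathrm{Re}(s)\le1$ are $1,\frac9{10},\frac56,\frac34,\frac7{10},\frac23$. By Theorem (0.1), the only poles in $\mathrm{Re}(s)>\frac34$ are those at $1$ and $\frac56$. We may therefore move the contour to $\mathrm{Re}(s)=\frac34+\epsilon$.

Q.E.D.
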